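\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{unnumtheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{question}{Question}

\title{Unknots with few edges and large spanning disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n \geq 3$, let $T(n)$ be the least number such that every unknotted polygon in $\R^3$ with at most $n$ edges bounds an embedded disk made of at most $T(n)$ flat triangles. Hass, Snoeyink and Thurston showed that $T(n) \geq 2^{\Omega(n)}$, and Hass, Lagarias and Thurston showed that $T(n) \leq 2^{O(n^2)}$. We improve both bounds and determine the exponent: for every $\varepsilon > 0$ and all large $n$,
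$$2^{n^{3/2 - \varepsilon}} \leq T(n) \leq 2^{n^{3/2 + \varepsilon}}.$$
\end{abstract}

\section{Introduction}

By a \emph{polygon} we mean a simple closed curve in $\R^3$ made of finitely many straight edges. An unknotted polygon $K$ bounds an embedded disk triangulated by flat triangles, where the edges of $K$ may be subdivided. We write $T(K)$ for the least possible number of triangles. Such a disk is the most direct certificate that $K$ is unknotted, so one would like to know how large it has to be. Hass, Snoeyink and Thurston found that it can be far larger than the polygon.

\begin{unnumtheorem}[Main theorem of \cite{HST}]
For every $j \geq 1$ there is an unknotted polygon $K$ with at most $10j + 9$ edges and $T(K) \geq 2^{j - 1}$.
\end{unnumtheorem}

The requirement that the surface be a disk is essential, since every polygon with $n$ edges bounds an embedded orientable surface with $O(n^2)$ triangles \cite{HL}. In the other direction, Hass, Lagarias and Thurston proved the following by normal surface theory.

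\begin{unnumtheorem}[\cite{HLT}]
There is a constant $C$ such that every unknotted polygon $K$ with $n$ edges has $T(K) \leq 2^{Cn^2}$.
\end{unnumtheorem}

Let $T(n)$ be the maximum of $T(K)$ over all unknotted polygons with at most $n$ edges. These two theorems place $\log T(n)$ between $n$ and $n^2$, up to constant factors, and to our knowledge neither exponent has been improved. The gap comes from the fact that $n$ straight edges can have on the order of $n^2$ crossings. The examples of \cite{HST} spend new edges on every doubling of the disk, while the upper bound has to allow for a doubling at every crossing.

A gap of the same kind, for torsion in the homology of simplicial complexes, was closed by Newman \cite{Newman}. He first realizes $\Z/m\Z$ by a telescope of about $\log m$ doubling gadgets, each on its own vertices. He then colors the vertices and identifies those of equal color, so that one vertex serves many gadgets. The torsion survives, and in dimension $d$ only $O((\log m)^{1/d})$ vertices remain. We follow this two-step plan with straight lines in the place of vertices. Our telescope is a sequence of narrow strips, each passing through the one before it, and we compress it so that $N$ doublings lie on only $N^{2/3 + o(1)}$ lines. We also show that nothing substantially better is possible. Our main result is as follows.

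\begin{theorem}\label{main}
There is a constant $C$ such that, for every $\varepsilon > 0$ and all sufficiently large $n$,
$$n^{3/2 - \varepsilon} \leq \log_2 T(n) \leq n^{3/2} \exp\bigl(C\sqrt{\log n}\bigr).$$
In particular $T(n) = 2^{n^{3/2 + o(1)}}$.
\end{theorem}

Newman obtains his coloring from the Lov\'asz Local Lemma. Our color classes have to be collinear, so we use an explicit self-similar construction instead. It is close in spirit to the long monotone paths in planar line arrangements of Balogh, Regev, Smyth, Steiger and Szegedy \cite{BRSSS}. For the upper bound we apply Guth's polynomial partition \cite{Guth} recursively. We take this recursion from Aronov and Sharir \cite{AS}, who used it to remove all depth cycles among $n$ lines with roughly $n^{3/2}$ cuts.

\section{Overview of the proof}\label{overview}

Fix a linear function $\tau \colon \R^3 \to \R$, called the \emph{height}, whose three coefficients are linearly independent over $\Q$. A vector $v$ is \emph{rising} if $\tau(v) > 0$. The polygons for the lower bound are built from paths of the following kind.

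\begin{definition}
Let $k \geq 1$. The \emph{roles} are the symbol $0$ and the pairs $(b, i)$ with $1 \leq b \leq k$ and $1 \leq i \leq 3$. They are joined by the \emph{arrows}
$$0 \to (b, 1) \to (b, 2) \to (b, 3) \to 0 \qquad (1 \leq b \leq k).$$
Suppose that every role $r$ is given a rising vector $v_r \in \Z^3$, and that any three of these vectors are linearly independent. A \emph{$k$-track} is a directed polygonal path in which every segment is a positive multiple of some $v_r$, and the roles of any two consecutive segments follow an arrow. Its \emph{turns} are its interior vertices, and its \emph{lines} are the distinct lines spanned by its segments.
\end{definition}

Each turn will be one doubling gadget, and each line will cost a bounded number of edges. The quantity being doubled is an integer Fox coloring \cite{Fox}, which we record as follows. Let $G$ be the group of maps $x \mapsto \pm x + b$ of the real line.

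\begin{definition}
A polygon $K$ \emph{carries} the integer $m \geq 0$ if there are polygons $A$ and $B$ with at most four edges each, disjoint from $K$ and from each other, and a homomorphism
$$\rho \colon \pi_1\bigl(\R^3 \setminus (K \cup A)\bigr) \to G$$
which sends meridians of $K$ to reflections, meridians of $A$ to translations by $\pm 1$, and the conjugacy class of $B$ to translations by $\pm m$.
\end{definition}

The first step, carried out in Section \ref{init}, turns a track into an unknot.

\begin{lemma}\label{const}
If there is a $k$-track with $N$ turns and $L$ lines, then there is an unknotted polygon with at most $8(k + 1)L$ edges which carries an integer $m \geq 2^N$.
\end{lemma}

The next lemma shows why this forces all spanning disks to be large.

\begin{lemma}\label{filling}
There is a constant $C_0$ such that if an unknotted polygon $K$ carries $m$, then $m \leq C_0 T(K)^4$.
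\end{lemma}
\begin{proof}
Let $D$ be a spanning disk with $T = T(K)$ triangles. Perturb $A$ and $B$ into general position, so that each crosses $D$ at most $4T$ times, and put $Y = \R^3 \setminus (D \cup A)$.

We first bound $\rho(\lambda)$ for a polygonal loop $\lambda$ in $Y$ with $O(T)$ edges. The linear part of $\rho(\lambda)$ is $(-1)^{\lk(\lambda, K)}$, since these two homomorphisms agree on meridians. Loops in $Y$ do not link $K$, so $\rho$ restricts to a homomorphism from $H_1(Y)$ to the group of translations. Let $\alpha_1, \alpha_2, \dots$ be the $O(T)$ components of $A \setminus D$. Close each $\alpha_j$ up to a loop $\bar{\alpha}_j$ by a path in $D$ with $O(T)$ edges. By Alexander duality $\lambda$ bounds a $2$-chain in $\R^3 \setminus D$, and the intersection number of this chain with $\alpha_j$ is $\lk(\lambda, \bar{\alpha}_j)$. Thus in $H_1(Y)$ the loop $\lambda$ is the sum of the meridians of the $\alpha_j$ with coefficients $\lk(\lambda, \bar{\alpha}_j)$. Counting crossings in a generic projection shows that each coefficient is $O(T^2)$. Hence $\rho(\lambda)$ is a translation by $O(T^3)$.

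If $B$ misses $D$ we are done. Otherwise fix a generic interior point $q$ of $D$. Every point of $B \cap D$ can be joined to $q$ by a path in the interior of $D$ which avoids $A$ and has $O(T)$ edges. Slide the crossings of $B$ to $q$ along these paths. This is a homotopy in the complement of $K \cup A$. It changes $B$ into a loop that alternates between a short segment crossing $D$ at $q$ and at most $4T$ paths in $Y$, each of which can be taken to have $O(T)$ edges.

Join the two ends of the short segment by a path $\kappa$ in $Y$ which runs alongside $D$, around $K$, and back on the other side. It needs only $O(T)$ edges, and together with the segment it forms a meridian $\mu$ of $K$. Inserting $\kappa$ and its inverse where necessary, we write $B$ as a product of copies of $\mu^{\pm 1}$ and at most $4T$ loops in $Y$ with $O(T)$ edges each. After conjugating $\rho$ we may assume that $\rho(\mu)$ is $x \mapsto -x$. Then $\rho(B)$ moves $0$ by at most $4T \cdot O(T^3)$.
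\end{proof}

A $1$-track with $N$ turns has at most $N + 1$ lines, so Lemmas \ref{const} and \ref{filling} already recover an exponential lower bound. The second step, in Section \ref{final}, is to make many segments share each line.

\begin{lemma}\label{compress}
For every $\varepsilon > 0$ there is a $k$ such that, for all large $N$, some $k$-track has at least $N$ turns and at most $N^{2/3 + \varepsilon}$ lines.
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Choose $\varepsilon' > 0$ so that $\beta = (2/3 + \varepsilon')^{-1}$ exceeds $3/2 - \varepsilon$, and let $k$ be given by Lemma \ref{compress} for $\varepsilon'$. For large $n$ put $N = \lfloor (n/(8k + 8))^{\beta} \rfloor$. By Lemmas \ref{compress} and \ref{const}, some unknotted polygon with at most $n$ edges carries an integer $m \geq 2^N$. Lemma \ref{filling} then gives
$$\log_2 T(n) \geq \tfrac{1}{4}(N - \log_2 C_0),$$
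which is at least $n^{3/2 - \varepsilon}$ for large $n$.
\end{proof}

For the upper bound we use curved cells in place of flat ones. A semialgebraic subset of $\R^3$ has \emph{complexity} at most $s$ if it is defined by a Boolean combination of at most $s$ polynomial inequalities of degree at most $s$.

\begin{lemma}\label{cells}
Let $K$ be a polygon with $n$ edges in the interior of a cube $Q$, and suppose that the coordinates of its vertices are algebraically independent. Then for some $s \leq n^{3/2} \exp(O(\sqrt{\log n}))$ the following hold.
\begin{enumerate}
\item The cube $Q$ is a union of at most $s$ closed semialgebraic $3$-balls with disjoint interiors, each of complexity at most $s$.
\item The union $X$ of their boundaries has a semialgebraic triangulation with at most $s$ triangles, in which $K$, $\partial Q$, and the boundary of each ball are subcomplexes.
\end{enumerate}
\end{lemma}

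Section \ref{upper} proves this lemma and deduces the upper bound from it.

\section{The Initial Construction}\label{init}

We will thicken the lines of a track to narrow strips and attach all of the strips to one disk. Say that a strip $S'$ \emph{pierces} a strip $S$ if they cross along a segment which runs from one side of $S'$ to the other and lies in the interior of $S$. When a strip of color $c$ pierces a strip of color $a$, its color changes to $2a - c$.

The lines of a compressed track meet at many points which are not turns, and the minus sign could cause cancellation there. To prevent this we place a guard strip of color $0$ just in front of each strip. The combined effect of the two is
$$c \ \longmapsto\ -c \ \longmapsto\ 2a + c,$$
so the extra intersections can only increase the colors.

\begin{proof}[Proof of Lemma \ref{const}]
Call two roles \emph{adjacent} if an arrow joins them. The adjacency graph consists of $k$ cycles of length four sharing the role $0$. In particular it has no triangles.

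\medskip
\emph{Step 1: separating the lines.} Translate all lines of each role $r$ by a vector $z_r$. For $r \neq r'$ put
$$F_{r r'}(z) = \det(z_r - z_{r'}, v_r, v_{r'}).$$
Two intersecting lines of roles $r$ and $r'$ still intersect afterwards if and only if $F_{rr'}(z) = 0$. Let $Z$ be the linear space on which $F_{rr'}$ vanishes for all adjacent $r$ and $r'$.

We claim that $F_{rr'}$ is not identically zero on $Z$ when $r$ and $r'$ are distinct and not adjacent. We may assume that $r \neq 0$. List the cycle containing $r$, in one of its two directions, as $q, r, s, t$ with $s \neq 0$. Then $r$ and $s$ have no neighbors outside this cycle. Write $v_q = \alpha v_r + \beta v_s + \gamma v_t$, put $z_r = v_q$ and $z_s = \gamma v_t$, and let all the other translations be zero. This $z$ lies in $Z$. Since $r' \notin \{q, r, s\}$, we have $F_{rr'}(z) = \det(v_q, v_r, v_{r'}) \neq 0$, as claimed.

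Now apply a small generic $z \in Z$. The turns persist and move only slightly, so we still have a track with $N$ turns and $L$ lines. Two of its lines can now meet only if their roles are adjacent, and hence no three are concurrent. We call these lines \emph{live}.

\medskip
\emph{Step 2: the guards.} Choose a small generic number $\eta_{rs} > 0$ for each arrow $r \to s$. For every live line $\ell$ of role $r$, add the \emph{guard} line $\ell - \eta_{rs} v_s$. If $\ell$ meets a live line $\ell'$ of role $s$ at $p$, then this guard meets $\ell'$ at $p - \eta_{rs} v_s$, just below $p$.

The guard meets no other line. Indeed, it is parallel to and distinct from $\ell$ and the other guards of $\ell$. As the numbers $\eta$ are small, it remains to consider a live line $\ell'$ which meets $\ell$, of role $r'$ say, and the guards of $\ell'$. Our guard meets $\ell'$ only if $\det(v_s, v_r, v_{r'}) = 0$, that is, only if $r' = s$. It meets the guard of $\ell'$ for an arrow $r' \to s'$ only if
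$$\eta_{rs} \det(v_s, v_r, v_{r'}) = \eta_{r's'} \det(v_{s'}, v_r, v_{r'}).$$
By genericity both determinants would vanish. Then $s = r'$ and $s' = r$, which is impossible since no two arrows are opposite.

There are now at most $(k + 1)L$ lines. We call their intersection points \emph{crossings}. After a translation, all crossings lie in the interior of a slab $0 \leq \tau \leq h$.

\medskip
\emph{Step 3: the polygon.} A role $s \neq 0$ has a unique incoming arrow $r \to s$, and we put $w_s = v_r$. Put $w_0 = v_{(1, 2)}$. Replace every line $\ell$ of direction $v_r$, live or guard, by the part of the strip
$$\ell + [-\omega_r, \omega_r] \, w_r$$
lying in the slab. Here all the widths $\omega_r$ are much smaller than the numbers $\eta$, and $\omega_0$ is much smaller than the other widths. Strips then meet only near crossings.

At a crossing, a line $\ell$ of direction $v_r$ meets a live line $\ell'$ of direction $v_s$, where $r \to s$. We claim that the strip of $\ell'$ pierces the strip of $\ell$. Note that $v_r, w_r, v_s$ are linearly independent. If $s \neq 0$, then $w_s = v_r$, so the planes of the two strips intersect exactly in $\ell$. This line cuts across the strip of $\ell'$ and is the center line of its own strip, as required. If $s = 0$, then $\ell'$ crosses the interior of the strip of $\ell$ transversally, and the claim holds because $\omega_0$ is much smaller than $\omega_r$.

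The bottom edges of the strips are short segments, centered at distinct points of the plane $\tau = 0$. With the widths small enough, their projections to a fixed generic axis in that plane are disjoint and nondegenerate. Joining each bottom edge to the next by a segment therefore gives a simple path. Consider the cylinder over this path, perpendicular to the plane. Keep its part with $-2 \leq \tau \leq 0$ under each bottom edge, and its part with $-2 \leq \tau \leq -1$ under each joining segment. This is an embedded disk shaped like a comb. Attaching the strips to its teeth gives an immersed disk, whose boundary is a polygon $K$ with at most eight edges per strip.

\medskip
\emph{Step 4: $K$ is unknotted.} The polygon meets the interior of a strip only where that strip is pierced. Take a highest crossing, and let $S$ be the piercing strip there. The part of $S$ from just below the crossing up to its top edge is not pierced. Removing this part therefore changes $K$ by an isotopy, and it eliminates the crossing without affecting the others. When all crossings have been eliminated in this way, the disk is embedded.

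\medskip
\emph{Step 5: the colors.} Let $\ell_0, \dots, \ell_N$ be the lines of the successive segments of the track, listed with repetitions, and let $p_i \in \ell_{i - 1} \cap \ell_i$ be the turns. Take a small flat triangle $E$, below all crossings, which is pierced by the strip of $\ell_0$ and meets nothing else. Let $A = \partial E$.

Give the comb the color $0$, and extend colors upward along the strips. The color of the strip of $\ell_0$ changes from $0$ to $1$ at $E$. A strip of color $c$ changes to color $2a - c$ where it pierces a strip of color $a$. There are no other changes. Treating the crossings in order of height shows that the colors are well defined.

Label each region of color $c$ by the reflection $\sigma_c(x) = 2c - x$, and label $E$ by the translation $g(x) = x + 1$. For a generic loop in the complement of $K \cup A$, let $\rho$ be the ordered product of the labels of the sheets that it crosses, where $E$ contributes $g$ or $g^{-1}$ according to the direction. During a generic homotopy this product could change only when the loop passes over a double segment. The identities
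$$\sigma_a \sigma_c \sigma_a = \sigma_{2a - c}, \qquad g \sigma_0 g^{-1} = \sigma_1$$
show that it does not, for the appropriate choice of direction at $E$. So $\rho$ is a homomorphism, and it has the required values on meridians.

Guards pierce nothing, so they have color $0$ throughout. Apart from $E$, a live strip does its piercing in close pairs: first a guard, and then the corresponding live strip. No other crossing lies between the two members of a pair. A pair changes the color $c$ to $2a + c$, where $a$ is the color of the pierced live strip at that point. By induction on height it follows that, outside the short stretches inside pairs, the color along every live strip is nonnegative and nondecreasing. Since the track rises, $p_{i + 1}$ lies above $p_i$ on $\ell_i$. Hence, by induction on $i$, the color of the strip of $\ell_i$ just above $p_i$ is at least $2^i$. In particular the strip of $\ell_N$ ends with a color $c \geq 2^N$.

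Finally, choose a guard of $\ell_N$. Let $B$ be a small parallelogram in the plane of these two lines, whose bottom side crosses both of them near the top of the slab, whose top side lies above the slab, and whose other sides are parallel to $\ell_N$. It crosses one sheet of color $c$, one sheet of color $0$, and nothing else. Thus $\rho(B)$ is a translation by $\pm 2c$, and $K$ carries $2c$.
\end{proof}

\section{The Final Construction}\label{final}

In this section we prove Lemma \ref{compress}. If copies of a track are placed at the $M$ points of a large cubical grid, then each line of the track has only $O(M^{2/3})$ distinct translates. The difficulty is that joining the copies costs $3M$ new lines, and these have to be shared at a later stage. For that we need their directions to be independent of $M$, which we achieve by replacing the grid with a Cantor set built from it.

\begin{lemma}\label{cantor}
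Let $V \subset \Z^3$ be a finite set in which any three or fewer vectors are linearly independent, and let $\delta > 0$. There are a constant $C$ and three further rising vectors $u_1, u_2, u_3 \in \Z^3$, such that $V \cup \{u_1, u_2, u_3\}$ has the same independence property and the following holds. For every $M$ there are points $p_1, \dots, p_M$ such that
\begin{enumerate}
\item each $p_{i + 1} - p_i$ lies in the open cone spanned by $u_1, u_2, u_3$, and
\item for each $v \in V$, the points are covered by $CM^{2/3 + \delta}$ lines of direction $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J = \{0, \dots, a - 1\}^3$. Every line of direction $v$ which meets $J$ contains a point $p \in J$ with $p + v \notin J$. So there are at most $\|v\|_1 a^2$ such lines. Fix $a \geq 2$ so large that this is at most $a^{2 + 3\delta}$ for every $v \in V$.

The height is injective on $J$, and we order $J$ by height. The finitely many rising vectors in $J - J$ can be rescaled to lie in the plane $\tau = 1$, where they are enclosed by a large triangle. Rational directions are dense, so after perturbing the vertices of this triangle we obtain rising integer vectors $u_1, u_2, u_3$ with the required independence, whose open cone contains every rising vector of $J - J$. Now fix $\lambda > 1$ so large that the open cone contains all finite sums
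$$e_0 + \lambda^{-1} e_1 + \lambda^{-2} e_2 + \cdots$$
in which every $e_j$ lies in $J - J$ and $e_0$ is rising.

Given $M$, let $m$ be minimal with $a^{3m} \geq M$. Order the set
$$J + \lambda J + \cdots + \lambda^{m - 1} J$$
lexicographically, comparing the coefficients of the highest powers first. By the choice of $\lambda$, a later point minus an earlier point lies in the open cone. In particular the $a^{3m}$ points are distinct. Projection along $v \in V$ is linear, so the image of this set has at most $(a^{2 + 3\delta})^m \leq a^{2 + 3\delta} M^{2/3 + \delta}$ elements. We take $p_1, \dots, p_M$ to be the first $M$ points.
\end{proof}

\begin{proof}[Proof of Lemma \ref{compress}]
Choose $0 < \delta < 1/3$ and $k$ with $\delta + 1/k < \varepsilon$. Let $v_0$ be any rising integer vector. For $b = 1, \dots, k$ in turn, apply Lemma \ref{cantor} to the set of all vectors chosen so far, and call the three new vectors $v_{(b, 1)}, v_{(b, 2)}, v_{(b, 3)}$. These vectors, and the largest constant $C$ that occurs, depend only on $\varepsilon$.

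Given $M \geq 2$, we build paths $P_0, \dots, P_k$, each beginning and ending with a segment of role $0$. The path $P_0$ is a single segment. Suppose that $P_{b - 1}$ has been built, and let $y$ be the vector from its start to its end. Let $p_1, \dots, p_M$ come from the $b$th application of Lemma \ref{cantor}. For small $\xi > 0$, all of the vectors
$$p_{i + 1} - p_i - \xi y$$
are positive combinations of $v_{(b, 1)}, v_{(b, 2)}, v_{(b, 3)}$. Start a translate of $\xi P_{b - 1}$ at each $p_i$, and join the end of each copy to the start of the next by three segments of roles $(b, 1), (b, 2), (b, 3)$. The result is $P_b$.

The path $P_k$ is a $k$-track with $M^k$ segments of role $0$, so it has $4(M^k - 1) \geq M^k$ turns. Let $L_b$ be the number of lines of $P_b$. Each line of $\xi P_{b - 1}$ has at most $CM^{2/3 + \delta}$ distinct translates in $P_b$, and therefore
$$L_0 = 1, \qquad L_b \leq CM^{2/3 + \delta} L_{b - 1} + 3M.$$
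It follows that
$$L_k = O\bigl(M^{1 + (k - 1)(2/3 + \delta)}\bigr) = O\bigl((M^k)^{2/3 + \delta + 1/k}\bigr),$$
where the implied constants depend only on $\varepsilon$. Taking $M = \lceil N^{1/k} \rceil$ proves the lemma.
\end{proof}

\section{Full proof of the upper bound}\label{upper}

Throughout this section $n$ is large and $d = \lceil \exp(\sqrt{\log n}) \rceil$. The proof has four steps.
\begin{enumerate}
\item Cut a cube into $n^{3/2} d^{O(1)}$ pieces, each of which has small complexity, few neighbors, and meets few edges of the polygon.
\item Triangulate the pieces separately and reconcile the triangulations. This proves Lemma \ref{cells}.
\item Show that a spanning disk which meets a certain fixed graph in few points can be replaced by one with few flat triangles.
\item Obtain such a disk from normal surface theory.
\end{enumerate}

We will use three known results. The first combines Guth's partition theorem with the standard bound on the number of components of the complement of a real hypersurface.

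\begin{unnumtheorem}[Polynomial partition \cite{Guth, Warren}]
There is a constant $c \geq 1$ such that, for any $m$ lines in $\R^3$ and any $d \geq 1$, there is a nonzero polynomial $f$ of degree at most $d$ with the following property. The complement of its zero set $Z(f)$ has at most $cd^3$ components, and each component meets at most $cm/d^2$ of the lines.
\end{unnumtheorem}

\begin{unnumtheorem}[Semialgebraic triangulation in fixed dimension \cite{BPR, SS}]
Suppose that a compact set in $\R^3$ and at most $s$ of its subsets all have complexity at most $s$. Then the set has a semialgebraic triangulation with $s^{O(1)}$ simplices, each of complexity $s^{O(1)}$, in which each of the subsets is a union of open simplices. Also, the closure of a set of complexity at most $s$ in $\R^3$ has complexity $s^{O(1)}$.
\end{unnumtheorem}

\begin{unnumtheorem}[Normal disks \cite{HLP, JT}]
A solid torus triangulated with $t$ tetrahedra has a normal meridian disk consisting of $2^{O(t)}$ triangles and quadrilaterals.
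\end{unnumtheorem}

\subsection{The pieces}

\begin{lemma}\label{pieces}
Let $K$ and $Q$ be as in Lemma \ref{cells}. Then $Q$ is a union of $n^{3/2} d^{O(1)}$ compact sets, called pieces, such that
\begin{enumerate}
\item any two pieces intersect in a nowhere dense subset of $\R^3$,
\item each piece meets $d^{O(1)}$ other pieces and $d^{O(1)}$ edges of $K$, and
\item each piece is a union of components of a compact set of complexity $d^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be the least integer with $n(c/d^2)^h \leq 1$. Then $h = O(\sqrt{\log n})$. Thus $h$ and $c^h$ are $d^{O(1)}$, and $d^h \leq n^{1/2} d^{O(1)}$.

\medskip
\emph{The tree.} We build a rooted tree of depth $h$ in which every node has a list of edges of $K$. The root lists all of the edges. At a node $v$ of depth less than $h$, let $f_v$ be a partitioning polynomial for the lines spanned by the listed edges. Give $v$ one child for each component of $\R^3 \setminus Z(f_v)$, and let the child list those edges of $v$ which meet that component. At depth $j$ there are at most $(cd^3)^j$ nodes, each listing at most $n(c/d^2)^j$ edges. So the tree has $n^{3/2} d^{O(1)}$ nodes, and a leaf lists at most one edge. Let $U_v$ be the intersection of the components on the path from the root to $v$, with $U_v = \R^3$ for the root. Only the edges listed at $v$ can meet $U_v$.

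Let $\varphi_v$ be the minimum of $|f_w|$ over the proper ancestors $w$ of $v$, with $\varphi_v = \infty$ for the root. If $v$ is not a leaf, put $\psi_v = \min(\varphi_v, |f_v|)$. For a small $\eta > 0$, to be chosen below, and a node $v$ of depth $j$, define
$$N_v = \{p \in Q \cap U_v : \varphi_v(p) \geq j\eta, \ \ \psi_v(p) \leq (j + 1)\eta\},$$
where the last condition is omitted for leaves. These sets cover $Q$: given $p$, descend from the root for as long as the last condition fails.

Suppose that $N_v$ and $N_w$ share a point, where $v \neq w$. Then one node is a descendant of the other, say $w$ has depth $j' > j$. At the common point
$$(j + 1)\eta \geq \psi_v \geq \varphi_w \geq j'\eta.$$
So $w$ is a child of $v$, and the intersection lies in the nowhere dense set $\psi_v = (j + 1)\eta$.

\medskip
\emph{The punctures.} A nonzero polynomial of degree at most $d$ vanishes at fewer than $\binom{d + 3}{3}$ vertices of $K$. Otherwise the determinant of a square matrix of monomials evaluated at vertices would vanish, contradicting algebraic independence. Thus $\psi_v$ vanishes identically on only $d^{O(1)}$ edges, which we call \emph{exceptional} for $v$. On every other listed edge it has at most $hd$ zeros. Let $\Pi_v$ be the set of these zeros, with $\Pi_v = \emptyset$ for a leaf. Then
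$$\sum_v |\Pi_v| \leq \sum_{j < h} (cd^3)^j \cdot n(c/d^2)^j \cdot hd \leq n^{3/2} d^{O(1)}.$$
Choose a linear function $x$ which is injective on the union of all the sets $\Pi_v$.

\medskip
\emph{The slabs.} We cut each $N_v$ by level planes of $x$. To make the cuts at neighboring nodes comparable we use weights, in the manner of fractional cascading \cite{CG}. The tree has maximum degree at most $\Delta = cd^3 + 1$. Put $\theta = 1/(2\Delta)$, so that $\sum_w \theta^{\dist(v, w)} \leq 2$ for every $v$. Let $\nu_w$ be the counting measure of $x(\Pi_w)$, and let
$$\mu_v = \sum_w \theta^{\dist(v, w)} \nu_w.$$
Every atom of $\mu_v$ has mass at most $2$. Sweeping from left to right, we can therefore cut $\R$, at points which are not atoms, into intervals of $\mu_v$-mass at most $4$, all but the last of which have mass at least $2$. The \emph{slabs} of $v$ are the preimages under $x$ of the closures of these intervals. The pieces are the intersections of each $N_v$ with the slabs of $v$. Their number is at most
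$$\sum_v \bigl(1 + \tfrac{1}{2}\mu_v(\R)\bigr) \leq \sum_v \bigl(1 + |\Pi_v|\bigr) \leq n^{3/2} d^{O(1)}.$$

Property 1 is now clear. If $u$ and $v$ are neighbors in the tree, then $\mu_u \leq \mu_v/\theta$, so a slab of $v$ meets $O(1/\theta)$ slabs of $u$. Hence every piece meets $d^{O(1)}$ others.

The slabs do not depend on $\eta$. By compactness we may choose $\eta$ so small that, for every non-leaf $v$ and every listed edge $e$ which is not exceptional, the set $\{p \in e : \psi_v(p) \leq h\eta\}$ meets only those slabs of $v$ which contain a point of $\Pi_v \cap e$. A slab of $v$ contains at most four points of $\Pi_v$. So a piece of $N_v$ meets at most eight edges besides the exceptional ones. A piece belonging to a leaf meets at most one edge. This proves property 2.

Finally, omit the condition $p \in U_v$ from the definition of a piece. What remains is a compact set of complexity $d^{O(1)}$ which avoids $Z(f_w)$ for every proper ancestor $w$ of $v$. Each of its components is therefore contained in $U_v$ or disjoint from it, which proves property 3.
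\end{proof}

\subsection{Gluing the pieces}

\begin{proof}[Proof of Lemma \ref{cells}]
Triangulate each piece $P$ semialgebraically, so that $K \cap P$ and $\partial Q \cap P$ are subcomplexes. By Lemma \ref{pieces} this takes $d^{O(1)}$ simplices, each of complexity $d^{O(1)}$. Our balls are the closed tetrahedra of all of these triangulations. Their interiors are disjoint by property 1. They cover $Q$, since their union is closed and dense in $Q$.

The set $X$ is the union of the triangular faces of these tetrahedra, which we call \emph{patches}. There are $n^{3/2} d^{O(1)}$ patches, and each meets $d^{O(1)}$ others. The sphere $\partial Q$ is a union of patches, and $K$ lies in the union of the edges of the patches. Patches from different pieces may overlap, so we need a common subdivision.

Let $H$ be the union of the edges of all patches, together with the frontier of $\sigma \cap \sigma'$ in $\sigma$ for every ordered pair of patches $\sigma, \sigma'$. For each patch $\sigma$, the set $H \cap \sigma$ is compact, has dimension one, and has complexity $d^{O(1)}$. So it becomes a finite graph once $d^{O(1)}$ of its points are declared to be vertices. Use as the vertices of $H$ all of the points declared for all of the patches. Since a patch meets only $d^{O(1)}$ others, each $H \cap \sigma$ is still a graph with $d^{O(1)}$ vertices and edges.

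Suppose that a component of $\sigma \setminus H$ meets another patch $\sigma'$. It avoids the frontier of $\sigma \cap \sigma'$ in $\sigma$, so it is contained in $\sigma'$. By symmetry it is then also a component of $\sigma' \setminus H$. Thus $X \setminus H$ is a disjoint union of regions, each of which is a face of one of the plane graphs $H \cap \sigma$.

Treat each region once. Cut it into an open disk by adding $d^{O(1)}$ semialgebraic arcs between existing vertices, and cone this disk from an interior point. After two barycentric subdivisions we have a triangulation of $X$ with $n^{3/2} d^{O(1)}$ triangles. The graph $H$ and all of the patches are subcomplexes, and therefore so are $K$, $\partial Q$, and the boundary of each ball.
\end{proof}

\subsection{Flattening a disk}

\begin{definition}
A \emph{frame} for a polygon $K$ is a subdivision into convex cells, by finitely many planes, of a box containing $K$ in its interior, such that
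\begin{enumerate}
\item the $1$-skeleton $\Gamma$ misses $K$, and the $2$-skeleton misses the vertices of $K$,
\item each $2$-cell meets $K$ in at most one point, and
\item each $3$-cell which meets $K$ does so in a segment, or in two segments joined at a vertex of $K$.
\end{enumerate}
\end{definition}

A polygon with $n \geq 4$ edges has a frame with $O(n^2)$ planes, in any box containing it in its interior. To see this, first strictly separate each pair of nonadjacent edges by a generic plane. A cell then meets at most two edges, and they are adjacent. Next, for each vertex $w$, take a plane through $w$ and no other vertex, with the two edges at $w$ on opposite sides. Move these planes slightly, so that the plane for $w$ misses one of the two edges and crosses the other at a point $w'$, and no other plane meets the segment $ww'$. Now a $3$-cell which meets both edges contains $w$, and no $2$-cell meets both. A last small perturbation moves $\Gamma$ off $K$.

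A frame remains a frame if it is translated slightly, or if the vertices of $K$ are moved slightly, and the cyclic sequence of $2$-cells crossed by the polygon does not change.

\begin{lemma}\label{flatten}
Suppose that $K$ and $K'$ have a common frame with $O(n^2)$ planes, and that they cross the same cyclic sequence of $2$-cells. Suppose that $K'$ bounds a tame embedded disk $D$ in the interior of the box, which is transverse to the cells and meets $\Gamma$ in $W$ points. Then $T(K) \leq (n + W)^{O(1)}$.
\end{lemma}
\begin{proof}
The disk meets a $2$-cell $F$ in disjoint circles and arcs. The arcs have both ends on $\partial F$, except that if $K'$ crosses $F$, one \emph{special} arc joins the crossing point to $\partial F$. Consider the union of $K'$ with all of these curves, and let $H$ be its component containing $K'$. This is a connected graph in $D$ containing $\partial D$, so its faces are open disks.

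For a $3$-cell $C$, the set $H \cap C$ is a union of disjoint boundary circles of the surface $D \cap C$. They lie in $\partial C$, except that if $K'$ meets $C$, one \emph{special} circle consists of $K' \cap C$ and a path in $\partial C$. As $C$ varies, these circles are exactly the boundaries of the faces of $H$. It therefore suffices to redraw $H$ polygonally, with $K$ in the place of $K'$, and to fill the circles in each $C$ by disjoint flat disks with interiors inside $C$.

In a $2$-cell $F$, take as center the point $K \cap F$ if there is one, and any interior point otherwise. Replace the special arc by the segment from the center to its end on $\partial F$. Call this end the base point. If there is no special arc, choose a generic base point on $\partial F$. Every other arc of $H \cap F$ cuts off a path in $\partial F$ which avoids the base point, and any two of these paths are nested or disjoint. Replace the arc by a copy of its path scaled toward the center, together with the two radial segments at its ends. If larger paths are scaled further inward, then the new arcs are disjoint. They join the same points of $\Gamma$ as before, and each has $O(n^2)$ edges.

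We do the same one dimension higher. In a $3$-cell $C$, choose an interior center so that $K \cap C$, if nonempty, is the cone from the center over its two ends. Fill the special circle by the cone over its path in $\partial C$. Every other circle bounds a disk in $\partial C$ which avoids this path, or avoids a generic base point if there is no special circle. Any two of these disks are nested or disjoint. Fill the circle by a radial annulus and a copy of its disk scaled toward the center, with larger disks scaled further inward.

These fillings are disjoint within each cell, and their union over all cells is an embedded disk bounded by $K$. It consists of $(n + W)^{O(1)}$ planar polygonal regions, each with $(n + W)^{O(1)}$ corners, so it can be triangulated with $(n + W)^{O(1)}$ flat triangles.
\end{proof}

\subsection{Completing the argument}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
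Let $K$ be an unknotted polygon with $n$ edges. Choose a cube $Q$ containing $K$ in its interior, and a frame with $O(n^2)$ planes whose box contains $Q$ in its interior. Move the vertices of $K$ slightly to obtain an unknotted polygon $K'$ with algebraically independent coordinates. Apply Lemma \ref{cells} to $K'$, obtaining $s$, the balls, and $X$.

The set $X$ is a smooth surface away from a semialgebraic subset of dimension at most one. After a small generic translation of the frame, $\Gamma$ meets $X$ only at smooth points, transversally, and in the interiors of its own edges. The number of edges of $\Gamma$, the number of balls, and their complexities are all polynomial in $n$. Hence
$$|\Gamma \cap X| \leq n^{O(1)}.$$

Regard the closure of $S^3 \setminus Q$ as one more ball. Take a semialgebraic triangulation of the box in which the simplices of $X$, the balls in $Q$, and the cells of the frame are subcomplexes, and extend it to $S^3$ by a cone. We use it only to fix a piecewise linear structure, so its size is irrelevant.

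In each ball choose a thin collar of the boundary in which $\Gamma$ consists of collar lines, one for each point where $\Gamma$ meets the boundary. Extend the collar to a cone structure on the ball. Coning the triangulated boundaries in this way gives a triangulation $\mathcal{T}$ of $S^3$ with at most $2s$ tetrahedra and with $K'$ in its $1$-skeleton. Let $R$ be the union, over all balls, of the cone lines from the apex to the points where $\Gamma$ meets the boundary. Then $R$ consists of $n^{O(1)}$ segments which are straight in $\mathcal{T}$. It misses $K'$, and it coincides with $\Gamma$ inside the collars.

Take a second derived subdivision of $\mathcal{T}$ in which the neighborhood of $K'$ is thin enough to miss $R$. The closure of the complement of this neighborhood is a solid torus with $O(s)$ tetrahedra. So it has a normal meridian disk made of $2^{O(s)}$ triangles which are linear in $\mathcal{T}$. This disk avoids the apexes, and in general position each of its triangles meets each segment of $R$ at most once. Its boundary is a longitude of $K'$, so an annulus inside the neighborhood extends it to a disk $D$ with $\partial D = K'$. The annulus misses $R$, and therefore
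$$|D \cap R| \leq n^{O(1)} 2^{O(s)}.$$

Since $D$ avoids the apexes, we can push it into the collars by an isotopy which fixes $X$ and preserves $R$. It then lies inside the box, and $D \cap \Gamma = D \cap R$. A further small isotopy, fixed on $K'$ and near $\Gamma$, makes it transverse to the $2$-cells of the frame. By Lemma \ref{flatten},
$$\log_2 T(K) \leq O(s + \log n) \leq n^{3/2} \exp\bigl(O(\sqrt{\log n})\bigr). \qedhere$$
\end{proof}

\section{A remark about knotted polygons}

Lemma \ref{cells} does not assume that the polygon is unknotted, and neither does the construction of $\mathcal{T}$ above. Removing a second derived neighborhood of the polygon gives the following. The usual construction from a knot diagram gives only $O(n^2)$.

\begin{corollary}\label{exterior}
The exterior of a polygonal knot with $n$ edges has a triangulation with at most $n^{3/2} \exp(O(\sqrt{\log n}))$ tetrahedra.
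\end{corollary}

The volume of a hyperbolic knot complement is at most a constant times the number of tetrahedra in a triangulation of the exterior, so the same bound holds for the volume.

\section{Concluding remarks and open problems}

Theorem \ref{main} determines the exponent, but both halves of the proof lose a factor of $n^{o(1)}$. In the lower bound, $k$ has to grow as $\varepsilon$ decreases, and the grids in Lemma \ref{cantor} grow with each application. In the upper bound, we lose a constant at each level of the tree and a power of $d$ in each piece.

\begin{question}
Is $\log T(n) = \Theta(n^{3/2})$?
\end{question}

The polygons of Section \ref{init} are unknotted, so their exteriors are solid tori, and they do not show that Corollary \ref{exterior} is sharp.

\begin{question}
Are there hyperbolic knots with $n$ edges whose complements have volume $n^{3/2 - o(1)}$?
\end{question}

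\end{document}
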